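\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\IV}{\mathsf V}
\newcommand{\MV}{\mathrm{MV}}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\seg}[1]{\underline{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

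\title[Multilinear maps beyond zonoids]{Multilinear maps beyond zonoids, and the reverse Alexandrov--Fenchel inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Breiding, B\"urgisser, Lerario and Mathis showed that a multilinear map between Euclidean spaces induces a monotone, Minkowski multilinear map of zonoids. We determine exactly when the zonoids can be replaced by arbitrary origin symmetric convex bodies: this is possible if and only if all bilinear slices of the map have rank at most two. The wedge product fails this test in the middle degrees. Its length, however, is defined for all convex bodies, and we prove that it remains submultiplicative. This settles the reverse Alexandrov--Fenchel conjecture of Betke--Weil and B\"or\"oczky--Hug, including the equality cases.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much of the multiplicative theory of zonoids survives for general convex bodies.

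For a Euclidean space $V$ we write $\ZZ(V)\subset\KK_0(V)\subset\KK(V)$ for the cones of centered zonoids, of origin symmetric convex bodies, and of all convex bodies. We put $\seg v:=\frac12[-v,v]$. The main theorem of Breiding, B\"urgisser, Lerario and Mathis \cite[Theorem 4.1]{BBLM} attaches to a multilinear map $M\colon V_1\times\dots\times V_p\to W$ a continuous, monotone, Minkowski multilinear map $\widehat M\colon\ZZ(V_1)\times\dots\times\ZZ(V_p)\to\ZZ(W)$ with
\begin{equation}\label{eq:seg}
\widehat M(\seg{v_1},\dots,\seg{v_p})=\seg{M(v_1,\dots,v_p)}.
\end{equation}
It builds on the tensor product of Aubrun and Lancien \cite{AL}. Later developments \cite{BBLM2,MS,SZ} admit noncentered zonoids and other topologies, but stay with zonoids and their differences. Yet the determinant induces the mixed volume, which needs no such restriction.

Our first result identifies all maps that share this feature of the determinant. For $i\ne j$, let $r_{ij}(M)$ be the largest rank of a bilinear form
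\[
(v_i,v_j)\mapsto\langle w,M(v_1,\dots,v_p)\rangle,
\]
where $w$ and the other $v_k$ are fixed arbitrarily. Choose any set $S$ of arguments. We prove in Theorem~\ref{thm:main} that $\widehat M$ has a monotone, Minkowski multilinear extension, in which the arguments in $S$ range over all origin symmetric convex bodies, if and only if
\begin{equation}\label{eq:rank}
r_{ij}(M)\le2\qquad\text{for all } i\in S \text{ and } j\ne i.
\end{equation}
The extension is unique and locally Lipschitz. The case $S=\emptyset$ is the construction of \cite{BBLM}. The main difficulty is sufficiency: a general body is generated by segments only with signed weights, so even the nonnegativity of the candidate support function is unclear. If $r_{ij}(M)\ge4$ for some $i,j\in S$, then no extension exists even without monotonicity or continuity (Proposition~\ref{prop:four}). In particular, with $m=\dim V$, the wedge product $K_1\wedge\dots\wedge K_d$ extends to $\KK_0(V)$ only for $d=1,m-1,m$.

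Our second result concerns the \emph{length} $\ell(K_1\wedge\dots\wedge K_d)$, which does extend. For arbitrary $K_i\in\KK(V)$, not necessarily symmetric, it is given by
\begin{equation}\label{eq:length}
\ell(K_1,\dots,K_d):=\frac{m!}{(m-d)!\,\kappa_{m-d}}\,\MV(K_1,\dots,K_d,B[m-d]).
\end{equation}
Here $B$ is the unit ball, $\kappa_j$ is the volume of the $j$-dimensional unit ball, and brackets indicate repetition. The length is submultiplicative in the zonoid algebra \cite[Theorem 4.5]{BBLM}. In Theorem~\ref{thm:sub} we show that
\begin{equation}\label{eq:sub}
\ell(K_1,\dots,K_a,L_1,\dots,L_b)\le\ell(K_1,\dots,K_a)\,\ell(L_1,\dots,L_b)
\end{equation}
for \emph{all} convex bodies, with an explicit remainder term. Denoting the intrinsic volumes by $\IV_d$, we obtain for $d_1+\dots+d_p=m$ the \emph{reverse Alexandrov--Fenchel inequality}
\begin{equation}\label{eq:rAF}
\frac{m!}{d_1!\cdots d_p!}\,\MV(K_1[d_1],\dots,K_p[d_p])\le\IV_{d_1}(K_1)\cdots\IV_{d_p}(K_p),
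\end{equation}
together with its equality cases (Corollary~\ref{cor:rAF}).

Inequality \eqref{eq:rAF} was suggested by Betke and Weil \cite{BW}, who proved it in the plane. B\"or\"oczky and Hug stated it as \cite[Conjecture 1.1]{BH2}. They proved it for $(d_1,d_2)=(1,m-1)$ in \cite{BH1}. In \cite{BH2} they proved it when all bodies but one are zonoids, and when all but two are zonoids and one of these two has multiplicity one. The case of zonoids is also \cite[Corollary 4.7]{BBLM}, and earlier special cases are in \cite{AFO,HS}. For general bodies one can apply the reverse Khovanskii--Teissier inequality \cite{LX}, or its recent generalization \cite{HMWX}, with the ball as reference body. For $a+b=m$ this gives \eqref{eq:sub} with the extra factor $\kappa_a\kappa_b/\kappa_m$, which is exponential in $m$ when $a=b$. Our proof deforms a Cartesian product into a Minkowski sum, much as in Gaussian interpolation. A Schl\"afli type formula, going back to Regge and to Cheeger, M\"uller and Schrader \cite{CMS}, shows that the length decreases along the way.

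\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:prelim} describes symmetric convex bodies by signed densities. Section~\ref{sec:thin} proves a positivity statement for such densities, from which we derive the extension theorem in Section~\ref{sec:ext}. Section~\ref{sec:length}, on the length, can be read independently.

\section{Convex bodies and signed densities}\label{sec:prelim}

Here we fix notation and reduce our problem to a dense class of bodies. Our reference for convex geometry is \cite{Sch}. All spaces are Euclidean and of finite dimension. A convex body $K$ is a nonempty compact convex set, and $h_K$ is its support function. A map of convex bodies is \emph{Minkowski multilinear} if it is additive and homogeneous for scalars $\lambda\ge0$ in each argument. It is \emph{monotone} if it preserves inclusion in each argument.

\subsection{Densities}

\begin{definition}
A \emph{density} of $K\in\KK_0(V)$ is a continuous, compactly supported function $\rho\colon V\to\R$, possibly of changing sign, such that
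\[
h_K(u)=\frac12\int_V|\langle u,x\rangle|\,\rho(x)\dd x\qquad(u\in V).
\]
\end{definition}

Every smooth even function on the sphere has the form $u\mapsto\int|\langle u,x\rangle|g(x)\dd x$ with $g$ continuous and even \cite[Theorem 3.5.4]{Sch}. Multiplying $g$ by a radial bump function, we see that every $K\in\KK_0(V)$ with $h_K$ smooth on the sphere has a density. Such bodies are dense in $\KK_0(V)$ by \cite[Theorem 3.4.1]{Sch}. Bodies with a nonnegative density are zonoids. They include $B$, and they are dense in $\ZZ(V)$, since they approximate zonotopes.

Convexity leaves the following trace on a signed density.

\begin{lemma}\label{lem:square}
For $1\le i\le q$, let $\rho_i$ be a density of $K_i\in\KK_0(V_i)$ and let $H_i\subset V_i$ be a linear hyperplane. Every multilinear form $\psi$ on $H=H_1\times\dots\times H_q$ satisfies
\[
\int_H\psi(x)^2\,\rho_1(x_1)\cdots\rho_q(x_q)\dd x\ge0.
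\]
\end{lemma}

\begin{proof}
Let $u$ be a unit normal of $H_i$ and $a\in H_i$. Then
\[
h_{K_i}(u+sa)=\frac12\int_{H_i}\int_\R|\tau+s\langle a,y\rangle|\,\rho_i(y+\tau u)\dd\tau\dd y.
\]
This convex function of $s$ has second derivative $\int_{H_i}\langle a,y\rangle^2\rho_i(y)\dd y$ at $0$. So the operator $T_i:=\int_{H_i}yy^T\rho_i(y)\dd y$ is positive semidefinite. The integral in the lemma equals $\langle(T_1\otimes\dots\otimes T_q)\psi,\psi\rangle$.
\end{proof}

\subsection{Monotone multilinear maps}\label{sec:cones}
Fix $V_1,\dots,V_p$ and $S\subset\{1,\dots,p\}$. For $i\in S$, let $\CC_i:=\KK_0(V_i)$ and let $\DD_i$ consist of the bodies with a density. For $i\notin S$, let $\CC_i:=\ZZ(V_i)$ and let $\DD_i$ consist of the bodies with a nonnegative density. In both cases $\DD_i$ is a dense subcone of $\CC_i$ containing $B$.

\begin{lemma}\label{lem:extend}
A monotone, Minkowski multilinear map $\prod\DD_i\to\KK_0(W)$ extends to a map $\prod\CC_i\to\KK_0(W)$ with the same properties. Any such map on $\prod\CC_i$ is Lipschitz on bounded sets and is determined by its values on tuples of segments.
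\end{lemma}

\begin{proof}
Let $\Phi$ be such a map on either domain. Suppose that $K_i,L_i\subset RB$ have Hausdorff distance at most $\varepsilon$ for all $i$. Using $K_i\subset L_i+\varepsilon B$ in one argument after the other gives
\[
\Phi(K_1,\dots,K_p)\subset\Phi(L_1,\dots,L_p)+p\,\varepsilon R^{p-1}\Phi(B,\dots,B).
\]
This proves the Lipschitz bound and yields a continuous multilinear extension. The extension is monotone, because a pair $K\subset L$ is a limit of pairs $K_n\subset L_n+\varepsilon_nB$ in $\DD_i$.

The values on segments determine $\Phi$ on zonotopes, hence on zonoids. Splitting a density into its positive and negative parts shows that each $K\in\DD_i$ satisfies $K+Z_-=Z_+$ with zonoids $Z_\pm$. By cancellation, $\Phi$ is determined on $\prod\DD_i$, and by continuity everywhere.
\end{proof}

\section{Thin multilinear maps}\label{sec:thin}

In this section we show that maps with slices of low rank send products of signed densities to positive measures on projective space.

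\begin{definition}
A \emph{slice} of a multilinear form is a bilinear form obtained by fixing all but two arguments. The form is \emph{thin} if all its slices have rank at most two. A multilinear map $N\colon V_1\times\dots\times V_q\to U$ is \emph{thin} if the $(q+1)$-linear form $\langle u,N(v_1,\dots,v_q)\rangle$ is thin.
\end{definition}

We write $\mathcal F(U)$ for the space of continuous functions $f\colon U\to\R$ with $f(\lambda y)=|\lambda|f(y)$ for all real $\lambda$.

\begin{proposition}[Positivity]\label{prop:pos}
Let $N\colon V_1\times\dots\times V_q\to U$ be thin, and let $\rho_i$ be a density of $K_i\in\KK_0(V_i)$. For every nonnegative $f\in\mathcal F(U)$,
\begin{equation}\label{eq:pos}
\int f(N(v))\,\rho_1(v_1)\cdots\rho_q(v_q)\dd v\ge0.
\end{equation}
\end{proposition}

The idea is to fiber the domain by products of hyperplanes along which the direction of $N$ is constant, and to show that the Jacobian completes the integrand to a square. For the cross product of $m-1$ vectors in $\R^m$, this is the linear Blaschke--Petkantschin formula.

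\subsection{A fibration by products of hyperplanes}
In this subsection $q\ge1$, and $N\neq0$ is a thin map whose components are polynomials without a nonconstant common factor. Then the algebraic set $\{N=0\}$ has codimension at least two.

For $v=(v_1,\dots,v_q)$, let $N_i(v)\colon V_i\to U$ be the linear map obtained by varying the $i$th argument. By thinness it has rank at most two. We claim that the rank is two for some $v$. Otherwise, choose $e\in V_i$ such that $N'(v):=N_i(v)e$ is not identically zero. Then $N'$ and $N$ are everywhere linearly dependent, so $N'=gN$ for a rational function $g$. By coprimality $g$ is a polynomial. This is impossible, because $N'$ does not involve $v_i$.

It follows that
\[
\Omega:=\{v\mid N(v)\ne0\text{ and every }N_i(v)\text{ has rank two}\}
\]
is a nonempty Zariski open set. For $v\in\Omega$ put
\[
H_i(v):=\{x\in V_i\mid N_i(v)x\in\R N(v)\},\qquad H(v):=H_1(v)\times\dots\times H_q(v).
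\]
Each $H_i(v)$ is a hyperplane that contains $v_i$ and depends smoothly on $v$.

\begin{lemma}\label{lem:leaf}
For $v\in\Omega$ we have $N(H(v))\subset\R N(v)$, and $H(v')=H(v)$ for all $v'\in H(v)\cap\Omega$.
\end{lemma}

\begin{proof}
Fix $i\ne j$, $x\in H_i(v)$ and $y\in H_j(v)$. For $w\perp N(v)$, let $\beta$ be the slice of $\langle w,N\rangle$ in the arguments $i,j$, the others being those of $v$. Then $\beta(\cdot,v_j)$ vanishes on $H_i(v)$ and $\beta(v_i,\cdot)$ vanishes on $H_j(v)$. For $w$ outside two proper subspaces of $N(v)^\perp$, we can choose $a,b$ with $\beta(a,v_j)\ne0$ and $\beta(v_i,b)\ne0$. Evaluating $\beta$ on $(v_i,x,a)$ and $(v_j,y,b)$ gives the matrix
\[
\begin{pmatrix}0&0&\beta(v_i,b)\\0&\beta(x,y)&*\\\beta(a,v_j)&*&*\end{pmatrix}.
\]
It is singular by thinness, so $\beta(x,y)=0$. By continuity this holds for all $w\perp N(v)$. Thus $N$ stays on the line $\R N(v)$ when $v_i,v_j$ are replaced by $x,y$.

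Suppose now that $v'\in\Omega$ arises from $v$ by changing only $v_i$, within $H_i(v)$. Then $\R N(v')=\R N(v)$ and $H_i(v')=H_i(v)$. By the first paragraph, $H_j(v')\supset H_j(v)$ for $j\ne i$. Hence $H(v')=H(v)$. Changing one argument at a time inside a product neighborhood contained in $\Omega$, we get $N(v')\in\R N(v)$ for all $v'\in H(v)$ near $v$. As $N$ is polynomial, this holds on all of $H(v)$. Finally, it implies $H(v')\supset H(v)$ for every $v'\in H(v)\cap\Omega$, and the dimensions agree.
\end{proof}

So the sets $H(v)\cap\Omega$, which we call \emph{leaves}, partition $\Omega$. Each leaf is nonempty and Zariski open in $H(v)$, hence of full measure in it.

Fix $v\in\Omega$, and let $T\subset\Omega$ be a small open ball around $v$ in the $q$-dimensional affine space $v+H(v)^\perp$. For $v'$ near $v$, the space $H(v')$ meets $v+H(v)^\perp$ in exactly one point. This point depends continuously on $v'$ and equals $v$ when $v'=v$. Therefore $T$ meets each leaf at most once, and the union $\Omega_T$ of the leaves through $T$ contains a neighborhood of $v$.

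Choose unit normals $n_i(t)$ of $H_i(t)$ and linear isometries $O_i(t)\colon H_i(v)\to H_i(t)$, smooth in $t\in T$. Define
\[
\pi\colon T\times H(v)\to V_1\times\dots\times V_q,\qquad\pi(t,y):=(O_1(t)y_1,\dots,O_q(t)y_q).
\]
This map restricts to a bijection $\pi^{-1}(\Omega)\to\Omega_T$. In particular $\Omega_T$ is $\sigma$-compact. In orthonormal coordinates $t_1,\dots,t_q$ on $T$, the absolute Jacobian of $\pi$ is $|\chi_t(y)|$, where
\[
\chi_t(y):=\det\big(\langle n_i(t),\partial_{t_k}O_i(t)\,y_i\rangle\big)_{1\le i,k\le q}.
\]
This is a multilinear form in $y$. By Lemma~\ref{lem:leaf} we also have
\[
N(\pi(t,y))=\psi_t(y)\,N(t)
\]
with a nonzero multilinear form $\psi_t$ depending smoothly on $t$.

\begin{lemma}\label{lem:jac}
For every $t\in T$ there is $c(t)\in\R$ with $\chi_t=c(t)\psi_t$.
\end{lemma}

\begin{proof}
Suppose that $\psi_t(y)=0$ and that the differential of $\psi_t$ at $y$ is nonzero. Near $(t,y)$, the zero set of $\psi$ in $T\times H(v)$ is a smooth hypersurface. The map $\pi$ sends it into $\{N=0\}$, which has codimension at least two. So $\pi$ is not a local diffeomorphism at $(t,y)$, and $\chi_t(y)=0$.

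Now take $y$ with $\psi_t(y)\ne0$ and vary only $y_i$. Then $\psi_t$ becomes a nonzero linear form, and we have just seen that the linear form $\chi_t$ vanishes on its kernel. Hence $\chi_t/\psi_t$ does not depend on $y_i$. This holds for all $i$, so the rational function $\chi_t/\psi_t$ is constant.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}
We use induction on $q$. There is nothing to prove if $q=0$ or $N=0$.

Suppose first that the components of $N$ have a nonconstant common factor $\varphi$. A factor of a multilinear polynomial is homogeneous of degree zero or one in each argument. So $N=\varphi(v_I)N'(v_{I^c})$ for a nonempty set $I$ of arguments, with $\varphi$ and $N'$ multilinear. Fixing the complementary arguments shows that both are thin. The integral \eqref{eq:pos} is the product of
\[
\int f(N')\prod_{k\notin I}\rho_k\qquad\text{and}\qquad\int|\varphi|\prod_{k\in I}\rho_k.
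\]
The first factor is nonnegative by induction. For the second, pick $i\in I$ and write $\varphi=\langle v_i,N''\rangle$, where $N''$ is a thin map of the arguments in $I\setminus\{i\}$. Integration over $v_i$ leaves $2\int h_{K_i}(N'')\prod_{k\in I\setminus\{i\}}\rho_k$, which is nonnegative by induction as well.

If there is no common factor, we use the fibration. Countably many sets $\Omega_T$ cover $\Omega$. Removing from each the preceding ones, we partition $\Omega$ into Borel sets $E$, each a union of leaves within some $\Omega_T$. By the area formula and Lemma~\ref{lem:jac},
\begin{align*}
\int_Ef(N)\prod_i\rho_i
&=\int_{T\cap E}f(N(t))\int_{H(v)}|\psi_t(y)|\,|\chi_t(y)|\prod_i\rho_i(O_i(t)y_i)\dd y\dd t\\
&=\int_{T\cap E}f(N(t))\,|c(t)|\int_{H(v)}\psi_t(y)^2\prod_i\rho_i(O_i(t)y_i)\dd y\dd t.
\end{align*}
The inner integral is nonnegative by Lemma~\ref{lem:square}, applied on $H(t)$. The integrand in \eqref{eq:pos} is integrable and $\Omega$ has full measure, so summing over $E$ finishes the proof.\qed

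\section{Multilinear maps induced on convex bodies}\label{sec:ext}

We now prove the extension theorem and apply it to the products studied in \cite{BBLM}. We keep the notation $\CC_i$, $\DD_i$ of Section~\ref{sec:cones}.

\subsection{The extension theorem}

\begin{theorem}[Induced multilinear maps of convex bodies]\label{thm:main}
Let $M\colon V_1\times\dots\times V_p\to W$ be multilinear and $S\subset\{1,\dots,p\}$. Put $\CC_i=\KK_0(V_i)$ for $i\in S$ and $\CC_i=\ZZ(V_i)$ for $i\notin S$. The following are equivalent.
\begin{enumerate}
\item There is a monotone, Minkowski multilinear map $\widehat M\colon\CC_1\times\dots\times\CC_p\to\KK_0(W)$ satisfying \eqref{eq:seg}.
\item We have $r_{ij}(M)\le2$ for all $i\in S$ and $j\ne i$.
\end{enumerate}
In this case $\widehat M$ is unique and Lipschitz on bounded sets, and it agrees on zonoids with the map of \cite[Theorem 4.1]{BBLM}.
\end{theorem}

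\begin{proof}
The last sentence follows from Lemma~\ref{lem:extend}.

Assume (2). For $K_i\in\DD_i$ with densities $\rho_i$, nonnegative for $i\notin S$, define
\[
h(w):=\frac12\int|\langle w,M(v)\rangle|\,\rho_1(v_1)\cdots\rho_p(v_p)\dd v.
\]
Fix $w$ and $j$, and write $\langle w,M(v)\rangle=\langle v_j,N\rangle$, where $N$ is multilinear in the other arguments. Then
\begin{equation}\label{eq:slot}
h(w)=\int h_{K_j}(N)\prod_{i\ne j}\rho_i.
\end{equation}
So $h$ does not depend on the choice of $\rho_j$, and it is Minkowski linear in $K_j$.

We show that $h(w)$ is monotone in $K_j$. Let $K_j\subset K_j'$, and fix the vectors $v_i$ with $i\notin S\cup\{j\}$. Of any two indices in $S\cup\{j\}$, at least one lies in $S$. By (2), $N$ is therefore a thin map of the arguments in $S\setminus\{j\}$. Apply Proposition~\ref{prop:pos} with $f=h_{K_j'}-h_{K_j}$, and integrate over the fixed vectors, whose densities are nonnegative. By \eqref{eq:slot} this gives the claim.

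Next we show that $h$ is a support function. Let $\Pi$ be the orthogonal projection onto a subspace $W'\subset W$ of dimension at most two. After fixing the arguments outside $S$, the map $\Pi M$ is thin. Indeed, slices in two arguments from $S$ are covered by (2), and slices involving $W'$ have rank at most $\dim W'$. By Proposition~\ref{prop:pos},
\[
f\mapsto\int f(\Pi M(v))\prod_i\rho_i(v_i)\dd v
\]
is a positive linear functional on $\mathcal F(W')$. It is thus given by a positive measure $\nu$ on the unit sphere of $W'$, and $h(w)=\frac12\int|\langle w,y\rangle|\,\nu(\mathrm dy)$ for $w\in W'$. So $h$ is even and sublinear on every plane, hence on $W$.

We have constructed a monotone, Minkowski multilinear map $\prod\DD_i\to\KK_0(W)$. It extends by Lemma~\ref{lem:extend}. Letting $\rho_i$ be nonnegative approximations of the point mass at $v_i$ gives \eqref{eq:seg}. This proves (1).

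Conversely, assume (1), and let $i\in S$ and $j\ne i$. Fix $w$ and the vectors $v_k$ for $k\ne i,j$. Write the resulting slice as $\langle Av_i,v_j\rangle$ with $A\colon V_i\to V_j$ linear. Let $b(K,L)$ be the value at $w$ of the support function of $\widehat M$, evaluated at $K$ in position $i$, at $L$ in position $j$, and at $\seg{v_k}$ elsewhere. For $y\in V_j$, the functions $b(K,\seg y)$ and $h_{AK}(y)$ of $K\in\KK_0(V_i)$ are nonnegative, monotone and Minkowski linear, and they agree on segments. By Lemma~\ref{lem:extend} they are equal.

Now fix $K$. The rule $h_L-h_{L'}\mapsto b(K,L)-b(K,L')$, for $L,L'\in\ZZ(V_j)$, defines a positive linear functional on a space of continuous functions on the sphere that contains the constants. By the Hahn--Banach and Riesz theorems it is given by a positive measure $\nu$. Hence
\[
h_{AK}(y)=b(K,\seg y)=\frac12\int|\langle y,u\rangle|\,\nu(\mathrm du),
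\]
so $AK$ is a zonoid. If $A$ had rank at least three, we could choose $K$ such that $AK$ is a three-dimensional octahedron. Having triangular faces, an octahedron is not a zonoid \cite[\S3.5]{Sch}. This proves (2).
\end{proof}

\begin{example}
The tensor product $V_1\times V_2\to V_1\otimes V_2$ has $r_{12}=\min(\dim V_1,\dim V_2)$. If both dimensions are at least three, then neither argument can be enlarged to all symmetric bodies.
\end{example}

\begin{example}
The determinant satisfies \eqref{eq:rank} in all arguments, and so does the cross product of $m-1$ vectors. They give the mixed volume and the mixed projection body, up to constants. For an example that is not alternating, take the $p$-fold multiplication of the algebra $\R\oplus E$ with $(s,x)(t,y)=(st,sy+tx)$. Its slices have the form $cst+s\langle a,y\rangle+t\langle a,x\rangle$, of rank at most two. So this multiplication extends to all of $\KK_0(\R\oplus E)$, in every dimension.
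\end{example}

\subsection{Dropping monotonicity}
From rank four on, the obstruction does not depend on any regularity assumption.

\begin{proposition}\label{prop:four}
If $r_{ij}(M)\ge4$ for some $i,j\in S$, then the induced map of zonoids has no Minkowski multilinear extension $\prod\CC_k\to\KK_0(W)$.
\end{proposition}

\begin{proof}
Suppose it had one. Choose a slice of rank at least four, and linear maps $\R^4\to V_i$ and $\R^4\to V_j$ that pull it back to the standard inner product. As in the previous proof we obtain a nonnegative, Minkowski bilinear function $b$ on $\KK_0(\R^4)^2$. Write $Cg(u):=\int_{S^3}|\langle u,x\rangle|g(x)\dd x$. If $h_L=Cg$ with $g\ge0$ and $K$ is a zonoid, then $b(K,L)=2\int_{S^3}h_Kg$. By additivity, this formula persists for all $K,L$ with smooth support functions, $g$ now being signed.

By the Funk--Hecke formula, $C$ acts on spherical harmonics of degree $2k$ as multiplication by
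\[
\frac{4\pi}{2k+1}\int_0^{\pi/2}\sin(2\theta)\sin((2k+1)\theta)\dd\theta=\frac{8\pi(-1)^{k+1}}{(2k-1)(2k+1)(2k+3)}.
\]
Let $h_{2k}$ be the harmonic components of a smooth $h_K$. Then
\begin{equation}\label{eq:harm}
4\pi\,b(K,K)=\sum_{k\ge0}(-1)^{k+1}(2k-1)(2k+1)(2k+3)\,\|h_{2k}\|_{L^2}^2.
\end{equation}

Write $x=(x',x'')\in\R^2\times\R^2$, and let $\Gamma$ be the group generated by $O(2)\times O(2)$ and the exchange of the two factors. On $S^3$, a $\Gamma$-invariant function is an even function of $s=\|x'\|^2-\|x''\|^2$. The Legendre polynomial $P_k(s)$ is a spherical harmonic of degree $2k$. So for $\Gamma$-invariant $K$ only even $k$ occur in \eqref{eq:harm}, and all terms with $k>0$ are nonpositive.

Consider the $\Gamma$-invariant support function $h(x)=\max(\|x'\|,\|x''\|)$. Its gradient jumps across the torus $s=0$. Hence $h$ is not in the Sobolev space $H^{3/2}(S^3)$, that is, $\sum k^3\|h_{2k}\|_{L^2}^2=\infty$. Approximate $h$ uniformly by smooth support functions and average these over $\Gamma$. By Fatou's lemma, the resulting bodies $K_n$ satisfy $b(K_n,K_n)\to-\infty$, a contradiction.
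\end{proof}

\begin{corollary}
Let $1\le d\le m=\dim V$. The wedge product $\ZZ(V)^d\to\ZZ(\Lambda^dV)$ has a Minkowski multilinear extension $\KK_0(V)^d\to\KK_0(\Lambda^dV)$ if and only if $d\in\{1,m-1,m\}$.
\end{corollary}

\begin{proof}
For these $d$, Theorem~\ref{thm:main} applies. For $2\le d\le m-2$, take $w=(e_1\wedge e_2+e_3\wedge e_4)\wedge e_5\wedge\dots\wedge e_{d+2}$ and $v_k=e_{k+2}$ for $k\ge3$. The resulting slice has rank four.
\end{proof}

\begin{remark}
The complex determinant on $\mathbb C^n$, $n\ge2$, has the slice $\operatorname{Re}(z_1w_2-z_2w_1)$ of rank four. So the product underlying the mixed $J$-volume of \cite{BBLM} does not extend either. We do not decide when a \emph{nonmonotone} extension exists in the presence of slices of rank exactly three.
\end{remark}

\section{The length and the reverse Alexandrov--Fenchel inequality}\label{sec:length}

In this section the bodies need not be symmetric, and $m=\dim V$. For a tuple $\bK=(K_1,\dots,K_d)$ in $\KK(V)$, the length $\ell(\bK)$ in \eqref{eq:length} is the coefficient of $\lambda_1\cdots\lambda_d$ in the polynomial $\IV_d(\sum\lambda_iK_i)$. It therefore does not depend on the ambient space. We set $\ell(\bK)=0$ for $d>m$. For zonoids, $\ell(\bK)=\ell(K_1\wedge\dots\wedge K_d)$ by polarizing \cite[Theorem 5.2]{BBLM}, and always $\ell(K[d])=d!\,\IV_d(K)$.

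The length is continuous, monotone and translation invariant. In particular
\begin{equation}\label{eq:lower}
\ell(\bK)\ge\|x_1\wedge\dots\wedge x_d\|\qquad\text{for all }x_i\in K_i-K_i.
\end{equation}
It is positive exactly when such $x_i$ can be chosen linearly independent \cite[Theorem 5.1.8]{Sch}. We denote by $\langle\bK\rangle$ the linear span of all the sets $K_i-K_i$.

\subsection{The first variation of the length}
Let $P$ be a polytope. For a face $F$, let $E_F$ be the linear space parallel to $F$, let $\Pi_F$ be the orthogonal projection onto $E_F$, and let $N_F\subset E_F^\perp$ be the normal cone. With the external angles $\gamma(F):=\int_{N_F}e^{-\pi\|u\|^2}\dd u$, we have
\[
\IV_d(P)=\sum_{\dim F=d}\gamma(F)\vol_d(F),
\]
see \cite[\S4.2]{Sch}. Let $A_t$ be a smooth family of invertible linear maps, and put $\Sigma_t:=(A_t^TA_t)^{-1}$. The normal cone of the face $A_tF$ of $A_tP$ is $A_t^{-T}N_F$. So its external angle is
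\begin{equation}\label{eq:angle}
\gamma_t(F)=\int_{N_F}e^{-\pi\langle u,\Sigma_tu\rangle}\dd u\ \Big/\int_{E_F^\perp}e^{-\pi\langle u,\Sigma_tu\rangle}\dd u.
\end{equation}

The next identity is of a known type; see \cite{CMS,Ber}. We include a short proof of the version we need.

\begin{lemma}[Schl\"afli formula]\label{lem:schlafli}
We have $\sum_{\dim F=d}\vol_d(A_tF)\,\gamma_t'(F)=0$.
\end{lemma}

\begin{proof}
Replacing $P$ by an image of it, we may assume that $t=0$ and $A_0=I$. Let $D:=\Sigma_0'$ and $\Pi:=I-\Pi_F$. Differentiating \eqref{eq:angle} gives
\[
\gamma_0'(F)=\int_{N_F}\Big(\tfrac12\tr(\Pi D)-\pi\langle u,Du\rangle\Big)e^{-\pi\|u\|^2}\dd u
=\frac12\int_{N_F}\operatorname{div}\big(e^{-\pi\|u\|^2}\Pi Du\big)\dd u,
\]
where the divergence is taken in $E_F^\perp$. The facets of $N_F$ are the cones $N_G$, where $G$ runs over the $(d+1)$-dimensional faces containing $F$; here $P$ counts as a face of itself. The outer unit normal of $N_F$ along $N_G$ is $-\nu_{F,G}$, where $\nu_{F,G}\in E_G$ is the outer unit normal of $G$ along $F$. By the divergence theorem,
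\[
\sum_F\vol_d(F)\gamma_0'(F)=-\frac12\sum_{\dim G=d+1}\int_{N_G}\Big\langle Du,\sum_{F\subset G}\vol_d(F)\,\nu_{F,G}\Big\rangle e^{-\pi\|u\|^2}\dd u.
\]
The inner sum vanishes by Minkowski's relation for the facets of $G$.
\end{proof}

Now let $\bK$ be a $d$-tuple of polytopes. The normal fan of $\sum\lambda_iK_i$ is the same for all positive $\lambda_i$. To a face $F=\sum F_i$ of $\sum K_i$ there corresponds the face $\sum\lambda_iF_i$, with the same $E_F$ and $N_F$. Its volume is a homogeneous polynomial in $\lambda$ of degree $\dim F$ with nonnegative coefficients. For $\dim F=d$, let $w(F)\ge0$ be the coefficient of $\lambda_1\cdots\lambda_d$, and let $J_t(F)$ be the factor by which $A_t$ scales volume on $E_F$. Apply Lemma~\ref{lem:schlafli} to $\sum\lambda_iK_i$ and compare coefficients. We get
\begin{equation}\label{eq:var}
\ell(A_t\bK)=\sum_{\dim F=d}w(F)\gamma_t(F)J_t(F),\qquad
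\frac{\mathrm d}{\mathrm dt}\ell(A_t\bK)=\sum_{\dim F=d}w(F)\gamma_t(F)J_t'(F).
\end{equation}

To handle general bodies we use the Gaussian form of Kubota's formula, due to Tsirelson \cite{Tsi}: $\IV_d(K)=c_d\,\mathbb E\vol_d(XK)$, where $X\colon V\to\R^d$ is a standard Gaussian matrix and $c_d$ is a constant. For invertible $A$ it gives
\[
\ell(A\bK)=d!\,c_d\int\MV(YK_1,\dots,YK_d)\,p_A(Y)\dd Y,
\]
where $p_A$ is the Gaussian density of $XA$. The mixed volume is $O(\|Y\|^d)$, uniformly for bounded $\bK$. Hence $\ell(A\bK)$ is real analytic in $A\in GL(V)$, and its derivative in $A$ is continuous in $\bK$.

\begin{definition}
We define the operator $Q(\bK)$ on $V$ by
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\ell((I+tA)\bK)=\tr(A\,Q(\bK))\qquad\text{for all linear } A\colon V\to V.
\]
\end{definition}

For polytopes, \eqref{eq:var} says that
\begin{equation}\label{eq:Q}
Q(\bK)=\sum_{\dim F=d}w(F)\gamma(F)\,\Pi_F.
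\end{equation}
By continuity, $Q(\bK)$ is always symmetric and positive semidefinite, with trace $d\,\ell(\bK)$.

\begin{lemma}\label{lem:image}
If $\ell(\bK)>0$, then the image of $Q(\bK)$ is $\langle\bK\rangle$.
\end{lemma}

\begin{proof}
For a unit vector $u$ put $D_s:=I+(s-1)uu^T$ and $g(s):=\ell(D_s\bK)$. Then $g'(1)=\langle u,Q(\bK)u\rangle$. If $u\perp\langle\bK\rangle$, then $g$ is constant, and so $Q(\bK)u=0$.

Conversely, assume $g'(1)=0$. The function $g$ is even, because $D_{-1}$ is a reflection. It is convex by Shephard's theorem that mixed volumes are convex along shadow systems with a common direction \cite[\S10.4]{Sch}; the ball in \eqref{eq:length} is a constant system. So $g$ is constant on $[-1,1]$, and by analyticity on $(0,\infty)$.

Suppose that some $x\in K_j-K_j$ is not orthogonal to $u$. Choose linearly independent $x_i\in K_i-K_i$. If all of them are orthogonal to $u$, replace $x_j$ by $x$, which keeps them independent. Their span is now not contained in $u^\perp$. By \eqref{eq:lower}, $g(s)\ge\|D_sx_1\wedge\dots\wedge D_sx_d\|\to\infty$, a contradiction. Thus the kernel of $Q(\bK)$ is $\langle\bK\rangle^\perp$.
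\end{proof}

\subsection{Submultiplicativity}

\begin{theorem}[Submultiplicativity of the length]\label{thm:sub}
Let $\bK=(K_1,\dots,K_a)$ and $\bL=(L_1,\dots,L_b)$ be tuples of convex bodies in $V$, with $1\le a,b\le m$. Then
\[
\ell(\bK,\bL)\ \le\ \ell(\bK)\,\ell(\bL)-\frac{\tr\big(Q(\bK)Q(\bL)\big)}{(2m+1)(2m+2)}\ \le\ \ell(\bK)\,\ell(\bL).
\]
If $\ell(\bK)\ell(\bL)>0$, then $\ell(\bK,\bL)=\ell(\bK)\ell(\bL)$ holds if and only if $\langle\bK\rangle\perp\langle\bL\rangle$.
\end{theorem}

\begin{proof}
The second inequality holds because both operators are positive semidefinite. For the first we may assume, by continuity, that all bodies are polytopes. Put $d:=a+b$. On $V\oplus V$ consider the maps
\[
A_t(x,y):=\big(x+ty,\sqrt{1-t^2}\,y\big),\qquad\|A_t(x,y)\|^2=\|x\|^2+\|y\|^2+2t\langle x,y\rangle.
\]
They are invertible for $0\le t<1$. Let $f(t)$ be the length of the image under $A_t$ of the $d$-tuple formed by the bodies $K_i\times\{0\}$ and $\{0\}\times L_j$. Then $f$ is continuous on $[0,1]$, and $f(1)=\ell(\bK,\bL)$.

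The sum of this tuple is $(\sum K_i)\times(\sum L_j)$, whose faces are the products $F\times G$ of faces. By homogeneity, a $d$-dimensional face has weight zero unless $\dim F=a$ and $\dim G=b$. In that case $w(F\times G)=w(F)w(G)$ and $\gamma_0(F\times G)=\gamma(F)\gamma(G)$. So \eqref{eq:var} yields $f(0)=\ell(\bK)\ell(\bL)$ and
\begin{equation}\label{eq:fprime}
f'(t)=\sum_{\dim F=a,\ \dim G=b}w(F)w(G)\,\gamma_t(F\times G)\,J_t'(F\times G).
\end{equation}

Let $C$ be the matrix of inner products between orthonormal bases of $E_F$ and $E_G$. Its singular values $c_k$ lie in $[0,1]$, and $\sum c_k^2=\tr(\Pi_F\Pi_G)$. We have
\[
J_t(F\times G)=\det\begin{pmatrix}I&tC\\tC^T&I\end{pmatrix}^{1/2}=\prod_k(1-t^2c_k^2)^{1/2}.
\]
This decreases in $t$, which already proves \eqref{eq:sub}. More precisely, there are at most $d$ factors and each lies in $[1-t,1]$, so
\[
-J_t'(F\times G)\ge t(1-t)^d\tr(\Pi_F\Pi_G).
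\]
The eigenvalues of $\Sigma_t$ are $1/(1\pm t)$, and the integrals in \eqref{eq:angle} have dimension $2m-d$. Hence
\[
\gamma_t(F\times G)\ge\Big(\frac{1-t}{1+t}\Big)^{(2m-d)/2}\gamma(F)\gamma(G)\ge(1-t)^{2m-d}\gamma(F)\gamma(G).
\]
Inserting both bounds into \eqref{eq:fprime} and using \eqref{eq:Q}, we obtain
\[
-f'(t)\ge t(1-t)^{2m}\tr\big(Q(\bK)Q(\bL)\big).
\]
Integration over $[0,1]$ gives the first inequality.

Now let the bodies be arbitrary, with $\ell(\bK,\bL)=\ell(\bK)\ell(\bL)>0$. Then $\tr(Q(\bK)Q(\bL))=0$, so these positive semidefinite operators have orthogonal images. By Lemma~\ref{lem:image}, $\langle\bK\rangle\perp\langle\bL\rangle$. Conversely, if the spans are orthogonal, then equality follows by comparing coefficients in the product formula $\IV_d(K\times L)=\sum_k\IV_k(K)\IV_{d-k}(L)$.
\end{proof}

We make no claim that the constant in the remainder term is optimal.

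\begin{corollary}[Reverse Alexandrov--Fenchel inequality]\label{cor:rAF}
Let $K_1,\dots,K_p\in\KK(V)$, and let $d_1,\dots,d_p\ge1$ be integers with sum $d\le m$. Then
\[
\frac{m!}{d_1!\cdots d_p!\,(m-d)!}\,\MV(K_1[d_1],\dots,K_p[d_p],B[m-d])\le\kappa_{m-d}\,\IV_{d_1}(K_1)\cdots\IV_{d_p}(K_p).
\]
If $\dim K_i\ge d_i$ for all $i$, then equality holds if and only if the affine hulls of the $K_i$ are pairwise orthogonal.
\end{corollary}

\begin{proof}
The inequality reads $\ell(K_1[d_1],\dots,K_p[d_p])\le\prod_i\ell(K_i[d_i])$, and it follows from $p-1$ applications of Theorem~\ref{thm:sub}. The dimension assumption makes the right hand side positive. So equality holds if and only if it holds at each step, with all lengths positive. This happens exactly when each $\langle K_i-K_i\rangle$ is orthogonal to the preceding ones.
\end{proof}

For $d=m$, orthogonality forces $\dim K_i=d_i$, and we obtain the full statement of \cite[Conjecture 1.1]{BH2}. For $p=2$ and $d_1=d_2=1$, the corollary removes the zonoid hypothesis from \cite[Theorem 1.2]{AFO}.

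We end with a consequence for Minkowski sums. Recall that the \emph{Wills functional} is $\mathcal W(K):=\sum_d\IV_d(K)$.

\begin{corollary}
For all $K,L\in\KK(V)$ and all $d$ we have $\IV_d(K+L)\le\sum_k\IV_k(K)\IV_{d-k}(L)$. In particular,
\[
\mathcal W(K+L)\le\mathcal W(K)\,\mathcal W(L).
\]
\end{corollary}

\begin{proof}
By multilinearity, $\IV_d(K+L)=\sum_k\ell(K[k],L[d-k])/(k!\,(d-k)!)$. Apply Theorem~\ref{thm:sub} to the terms with $0<k<d$, and sum over $d$.
\end{proof}

\end{document}
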